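\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\REV}{\mathrm{REV}}
\newcommand{\LA}{\mathrm{LA}}
\newcommand{\SP}{\mathrm{SP}}
\newcommand{\EF}{\mathrm{EF}}
\newcommand{\BLA}{\mathrm{BLA}}

\begin{document}

\title{Voluntary Entry and Simple Auctions\\ for Arbitrarily Correlated Bidders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study revenue maximization in a single-item auction with correlated values, assuming interim individual rationality. Cr\'emer and McLean extract the entire welfare when the distribution satisfies a full rank condition. No simple auction was known to be approximately optimal for every distribution, and Dobzinski and Shaulker gave evidence that none exists. We show that one does exist, provided that a bidder may decline to pay his fee and give up the item.

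Our auction is the better of Ronen's lookahead auction and a second-price auction with an optional entry fee, computed by a linear regression. It is deterministic, runs in polynomial time, and makes truthful bidding dominant whether or not a bidder enters. For every distribution it extracts at least $\frac15$ of the revenue of the best dominant-strategy interim IR mechanism, even a randomized one. With a menu of entry contracts, selling only to the highest bidder extracts more than $0.317$ of the optimal \emph{Bayesian} revenue.

If instead every type must participate in a dominant-strategy mechanism, then selling only to the highest bidder guarantees nothing, even with two bidders. For every number $n\ge2$ of bidders it is then NP-hard to approximate the optimal deterministic revenue within $\frac{1+\varepsilon}{n}$, whereas $\frac1{n+2}$ is achievable.
\end{abstract}

\section{Introduction}

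\subsubsection*{The Setting}

A seller offers one item to $n\ge 2$ bidders. Bidder $i$ privately knows his value $v_i$. The profile of values is drawn from a commonly known distribution $\F$, which may be arbitrarily correlated. The revenue that the seller can obtain depends on what she promises the bidders:
\begin{itemize}
\item \emph{Ex-post individual rationality (IR)}: a truthful bidder never has a negative profit.
\item \emph{Interim individual rationality}: a truthful bidder has a nonnegative expected profit, conditioned on his own value.
\end{itemize}
For independent values the two promises yield the same optimal revenue \cite{Mye81}. For correlated values they have led to two different theories.

The ex-post theory rests on Ronen's \emph{lookahead auction} \cite{Ron01}, which offers the highest bidder the best price given the other bids. For every distribution it extracts half of the optimal dominant-strategy revenue. Computing the optimal deterministic auction is NP-hard \cite{PP11}, but selling to one of the $k$ highest bidders brings the ratio close to $\frac{e}{e+1}$ \cite{DFK11,CHLW11,DU18}.

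The interim theory rests on the theorem of Cr\'emer and McLean \cite{CM85,CM88}. If the beliefs that each bidder holds at his different values are linearly independent, then a second-price auction with fees extracts the entire welfare. Without this full rank condition the optimal revenue can be a vanishing fraction of the welfare \cite{ACL16,FL21}. It can also be unboundedly larger than the ex-post revenue \cite{FL21}. Thus neither of the two classical auctions gives a general guarantee.

Dobzinski and Shaulker \cite{DS22} asked whether the interim theory has a counterpart of the lookahead auction, that is, a simple auction that is approximately optimal for all distributions. They constructed \emph{rigid} distributions, on which every good deterministic dominant-strategy mechanism has an allocation function of nearly linear Kolmogorov complexity, and concluded that such an auction is unlikely to exist. In this paper we identify the source of the obstruction and give such an auction.

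\subsubsection*{A Simple Auction via Voluntary Entry}

The standard model requires \emph{every} type of every bidder to be willing to participate. With independent values this is without loss of generality, since a type that would refuse can be given nothing and charged nothing. With correlated values and dominant strategies it is a real restriction. A bidder's fee cannot depend on his own bid, so the seller cannot exempt a type from it. A type of negligible probability can therefore veto a fee that all other types are willing to pay.

We remove this veto. Before bidding, each bidder decides whether to \emph{enter}. A bidder who stays out still submits a bid, but he receives nothing and pays nothing. After either decision, truthful bidding is a dominant strategy. The prior enters his reasoning only in deciding whether participation is worthwhile, which is the calculation that interim IR already asks of him.

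The auction is as follows (Section~\ref{sec:simple}). Let $W_i(v_i)$ be the expected profit of bidder $i$ in a second-price auction. Cr\'emer and McLean look for a fee $c_i(v_{-i})$ that solves the equations $\E[c_i\mid v_i]=W_i(v_i)$. These equations may have no solution. We take the fee that minimizes
\[
\E\,\bigl|\,W_i(v_i)-\E[c_i\mid v_i]\,\bigr|
\]
and offer entry to a second-price auction for this fee or for half of it. If the lookahead auction has a higher expected revenue, we run it instead.

\vspace{0.1in}\noindent\textbf{Theorem: } For every distribution, this deterministic polynomial-time auction extracts at least $\frac15$ of the revenue of every dominant-strategy interim IR mechanism, even a randomized one. Under the full rank condition it extracts the entire welfare.
\vspace{0.1in}

Because of the entry decision, the direct form of our auction is Bayesian incentive compatible rather than dominant-strategy incentive compatible. The same format, with suitably chosen fees, also obtains $\frac15$ of the optimum over the larger class of all dominant-strategy auctions with voluntary entry.

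\subsubsection*{A Lookahead Theorem for Bayesian Mechanisms}

We next compare with the optimum over \emph{all} Bayesian incentive compatible interim IR mechanisms (Section~\ref{sec:bayes}). Ronen's proof cancels every sale to a bidder who is not the highest. This step fails for Bayesian mechanisms, where a sale to one type may be what deters another type from imitating him. Fu, Liaw, Lu and Tang \cite{FLLT18} considered a Bayesian lookahead auction under ex-post IR and left its guarantee open. We prove a guarantee under interim IR, with no assumption on the distribution.

\vspace{0.1in}\noindent\textbf{Theorem: } For every distribution, some Bayesian incentive compatible interim IR mechanism that sells only to the highest bidder extracts more than $0.317$ of the optimal Bayesian revenue.
\vspace{0.1in}

The mechanism offers a menu of entry contracts that contain lotteries. We show that lotteries are necessary: deterministic mechanisms guarantee no positive fraction of this benchmark, even with two bidders. Both theorems extend to matroid constraints, and the second extends to many items with additive bidders. We do not claim that our constants are tight. No auction that sells only to the highest bidder can guarantee more than $\frac12$.

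\subsubsection*{The Price of Mandatory Participation}

Finally, we return to the standard model and determine how well it can be approximated (Section~\ref{sec:hard}).

\vspace{0.1in}\noindent\textbf{Theorem: } Consider dominant-strategy interim IR mechanisms, and fix $n\ge2$ and $\varepsilon>0$. Approximating the optimal deterministic revenue within $\frac{1+\varepsilon}{n}$ is NP-hard, and a ratio of $\frac1{n+2}$ is achievable in polynomial time. The worst-case gap between randomized and deterministic mechanisms is between $n$ and $n+2$. Mechanisms that sell only to the highest bidder guarantee no positive fraction of the optimum.
\vspace{0.1in}

The pessimism of \cite{DS22} is therefore justified in their model, in a strong computational form. It stems from the requirement that all types participate, and not from interim individual rationality itself.

\subsubsection*{Related Techniques}

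Menus of participation fees that precede a second-price auction were used for surplus extraction by Cr\'emer and McLean \cite{CM88} and by McAfee and Reny \cite{MR92}. B\"orgers \cite{Bor17} used optional side bets to improve on dominant-strategy mechanisms. The closest approximation result is Yao's \cite{Yao15} multi-item reduction, which combines sales to highest bidders with entry surcharges. It requires independence across items, and also across bidders when the benchmark is Bayesian. Like Yao, we discount prices to control which contract a bidder picks, an idea usually attributed to Nisan (see \cite{CHK07}). Charging the sales to low bidders to the second-highest value is Ronen's idea \cite{Ron01}.

Our separation of lotteries from deterministic mechanisms adapts the multi-item constructions of \cite{BCKW10,HN13}. The use of rare types to cap fees comes from \cite{DS22}. We add a gadget that makes a bidder's revenue depend on an arbitrary monotone CNF formula of his allocations.

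\section{Preliminaries}

The distribution $\F$ has finite support in $\mathbb R_{\ge0}^n$ and is given explicitly. Let $D_i$ be the set of values of bidder $i$ that have positive probability, and let $D=\prod_i D_i$. We call $v_{-i}$ the \emph{signal} of bidder $i$. The distribution satisfies the \emph{full rank condition} if for every $i$ the conditional distributions of $v_{-i}$ given $v_i$, for $v_i\in D_i$, are linearly independent.

A \emph{mechanism} consists of allocation probabilities $x:D\to[0,1]^n$ with $\sum_i x_i(v)\le1$, and expected payments $p:D\to\mathbb R^n$. It is \emph{deterministic} if $x$ takes values in $\{0,1\}^n$. Its revenue is $\E[\sum_i p_i(v)]$. It is \emph{dominant-strategy incentive compatible} (DSIC) if for all $i$, $v$ and $v_i'$,
\begin{equation}\label{eq:ic}
v_i x_i(v)-p_i(v)\ \ge\ v_i x_i(v_i',v_{-i})-p_i(v_i',v_{-i}).
\end{equation}
It is \emph{Bayesian incentive compatible} (BIC) if \eqref{eq:ic} holds in expectation over $v_{-i}$ given $v_i$. It is \emph{interim IR} if $\E[v_ix_i(v)-p_i(v)\mid v_i]\ge0$ for all $i$ and $v_i$.

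\begin{definition}
An \emph{auction with voluntary entry} consists of functions $x:D\to[0,1]^n$ and $p:D\to\mathbb R^n$ that satisfy \eqref{eq:ic}, and of entry rules $e_i:D_i\to\{0,1\}$. We require that $e_i(v_i)=1$ if $\E[v_ix_i(v)-p_i(v)\mid v_i]$ is positive, that $e_i(v_i)=0$ if it is negative, and that $\sum_i e_i(v_i)x_i(v)\le1$ for all $v$. Bidder $i$ receives the item with probability $e_i(v_i)x_i(v)$ and pays $e_i(v_i)p_i(v)$.
\end{definition}

A DSIC interim IR mechanism is the special case $e_i\equiv1$. Every auction with voluntary entry is BIC and interim IR, since the best plan of a bidder is to follow $e_i$ and bid truthfully. Hence
\[
\OPT_{\rm det}\ \le\ \OPT_{\rm DSIC}\ \le\ \OPT_{\rm entry}\ \le\ \OPT_{\rm BIC}.
\]
These denote the optimal interim IR revenues of, respectively, deterministic DSIC mechanisms, all DSIC mechanisms, auctions with voluntary entry, and BIC mechanisms.

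Let $t_i=\max_{j\ne i}v_j$. The \emph{highest bidder} is the bidder with the largest value, with ties broken by index. Let $\SP$ be the expected second-highest value. Since $\min(v_i,t_i)$ never exceeds the second-highest value, every feasible allocation $x$ satisfies
\begin{equation}\label{eq:sp}
\E\Bigl[\sum_i x_i(v)\min(v_i,t_i)\Bigr]\ \le\ \SP .
\end{equation}

\begin{definition}[\cite{Ron01}]
The \emph{lookahead auction} chooses, for each $i$ and $v_{-i}$, a price $r\ge t_i$ that maximizes $r\cdot\Pr[v_i\ge r\text{ and $i$ is highest}\mid v_{-i}]$. It offers the highest bidder his price. Its revenue is denoted $\LA$.
\end{definition}

The choice $r=t_i$ shows that $\LA\ge\SP$. We also use the familiar decomposition of a dominant-strategy payment into a price and a fee (cf.\ \cite{FL21,DS22}).

\begin{lemma}[Standard form]\label{lem:standard}
Suppose that $(x,p)$ satisfies \eqref{eq:ic}, and fix $i$ and $v_{-i}$. There are a fee $c_i(v_{-i})$ and numbers $q_d\ge0$ and $\tau_d\in[0,d]$, for $d\in D_i$, such that for all $v_i$,
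\[
x_i(v)=\sum_{d\le v_i}q_d,\qquad p_i(v)=c_i(v_{-i})+p_i^*(v),\qquad\text{where } p_i^*(v)=\sum_{d\le v_i}q_d\tau_d .
\]
\end{lemma}

\begin{proof}
For the lowest value $d$, set $q_d=x_i(d,v_{-i})$, $\tau_d=d$ and $c_i(v_{-i})=p_i(d,v_{-i})-dq_d$. For consecutive values $d'<d$, let $q_d$ be the increase in $x_i$ from $d'$ to $d$. By \eqref{eq:ic}, the increase in $p_i$ is at least $d'q_d$ and at most $dq_d$. Hence $q_d\ge0$, and the increase equals $q_d\tau_d$ for some $\tau_d\in[d',d]$.
\end{proof}

We call $p_i^*$ the \emph{price payment} and $u_i(v)=v_ix_i(v)-p_i^*(v)$ the \emph{gross profit}. Both lie in $[0,v_ix_i(v)]$.

\section{A Simple Auction for Every Distribution}\label{sec:simple}

In this section we define the auction and prove its guarantee. Write $W_i(v_i)=\E[(v_i-t_i)^+\mid v_i]$. For a fee schedule $c_i:D_{-i}\to\mathbb R$, write $\bar c_i(v_i)=\E[c_i(v_{-i})\mid v_i]$.

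\begin{definition}
In the \emph{entry-fee auction} $\EF(c)$, each bidder $i$ who enters pays $c_i(v_{-i})$. If the highest bidder $i$ has entered, he receives the item and also pays $t_i$. Otherwise the item is not sold. Bidder $i$ enters exactly when $\bar c_i(v_i)\le W_i(v_i)$.
\end{definition}

This is a deterministic auction with voluntary entry. It is feasible, and truthful bidding is dominant, for every combination of entry decisions.\footnote{A bidder who stays out is indifferent among his bids. To make the incentive strict, with a small probability the seller can cancel the auction and its fees and offer a random price to a random bidder. The entry decisions are unaffected.} Define
\[
\Gamma_i(c_i)=\E\bigl[\,W_i(v_i)-|W_i(v_i)-\bar c_i(v_i)|\,\bigr],
\]
and let $c_i^{\circ}$ maximize $\Gamma_i$. This is a least absolute deviation regression. It is a linear program with one variable for each signal of positive probability and one for each value. On all other signals we set the fee to $0$.

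\begin{theorem}\label{thm:simple}
For every distribution $\F$:
\begin{enumerate}
\item The best of the lookahead auction, $\EF(c^\circ)$ and $\EF(c^\circ/2)$ has revenue at least $\frac15\OPT_{\rm DSIC}$. It can be computed in polynomial time. Under the full rank condition its revenue is $\E[\max_i v_i]$.
\item The supremum of the revenues of the lookahead auction and of all entry-fee auctions is at least $\frac15\OPT_{\rm entry}$.
\end{enumerate}
\end{theorem}

The proof uses two lemmas. The first shows that halving a fee turns the regression objective into revenue.

\begin{lemma}\label{lem:half}
In $\EF(c/2)$, the expected fee paid by bidder $i$ with value $v_i$ is at least $\frac12\bigl(W_i(v_i)-|W_i(v_i)-\bar c_i(v_i)|\bigr)$. Consequently $\REV(\EF(c/2))\ge\frac12\sum_i\Gamma_i(c_i)$.
\end{lemma}

\begin{proof}
We have $W_i-|W_i-\bar c_i|=\min(\bar c_i,\,2W_i-\bar c_i)$. If $\bar c_i\le2W_i$, the bidder enters and pays $\bar c_i/2$ in expectation. Otherwise he pays $0$, and $2W_i-\bar c_i<0$. The payments $t_i$ only add revenue.
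\end{proof}

The second lemma bounds how much more gross profit an arbitrary auction can leave than the second-price auction does.

\begin{lemma}\label{lem:account}
For every auction with voluntary entry there are functions $\delta_i:D\to\mathbb R_{\ge0}$ such that $u_i(v)\le(v_i-t_i)^++\delta_i(v)$ for all $i$ and $v$, and
\[
\sum_i\E[e_i\delta_i]\le\SP,\qquad\qquad \sum_i\E[e_i(p_i^*+\delta_i)]\le\LA+\SP .
\]
\end{lemma}

\begin{proof}
In the notation of Lemma~\ref{lem:standard}, set
\[
\delta_i(v)=\sum_{d\le v_i}q_d\,\bigl(\min(v_i,t_i)-\tau_d\bigr)^+ .
\]
The bound on $u_i$ follows from the identity $v_i-\tau_d=(v_i-t_i)^++\min(v_i,t_i)-\tau_d$ and from $\sum_d q_d\le1$. Next, $\delta_i\le x_i\min(v_i,t_i)$. Applying \eqref{eq:sp} to the feasible allocation $(e_ix_i)_i$ gives $\sum_i\E[e_i\delta_i]\le\SP$.

For the last inequality, note that $\tau_d\le v_i$ whenever $d\le v_i$. Therefore
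\[
p_i^*(v)+\delta_i(v)=\sum_{d\le v_i}q_d\max\bigl(\tau_d,\min(v_i,t_i)\bigr)\ \le\ x_i(v)\min(v_i,t_i)+\sum_{d\le v_i:\ \tau_d>t_i}q_d\tau_d .
\]
After multiplying by $e_i$, the first terms contribute at most $\SP$, again by \eqref{eq:sp}. Given $v_{-i}$, the expectation of the last sum is at most $\sum_{d:\tau_d>t_i}q_d\,\tau_d\Pr[v_i\ge\tau_d\mid v_{-i}]$. Each price $\tau_d>t_i$ is available to the lookahead auction, so this is at most the revenue of that auction from bidder $i$ given $v_{-i}$. The last sums thus contribute at most $\LA$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Let $M$ be an auction with voluntary entry, in standard form with fees $c_i$. Put $U_i(v_i)=\E[u_i\mid v_i]$ and $\Delta_i(v_i)=\E[\delta_i\mid v_i]$. A value that enters has $\bar c_i\le U_i\le W_i+\Delta_i$. For such a value,
\begin{equation}\label{eq:key}
W_i-|W_i-\bar c_i|\ =\ \bar c_i-2(\bar c_i-W_i)^+\ \ge\ \bar c_i-2\Delta_i .
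\end{equation}

For the first part, let $M$ be DSIC and interim IR, so all values enter. Averaging \eqref{eq:key} gives $\E[c_i]\le\Gamma_i(c_i)+2\E[\delta_i]\le\Gamma_i(c_i^\circ)+2\E[\delta_i]$. By Lemmas~\ref{lem:half} and~\ref{lem:account},
\[
\REV(M)=\sum_i\E[c_i+p_i^*]\ \le\ \sum_i\Gamma_i(c_i^\circ)+\sum_i\E[p_i^*+2\delta_i]\ \le\ 2\,\REV(\EF(c^\circ/2))+\LA+2\,\SP .
\]
Since $\SP\le\LA$, one of the two auctions obtains $\frac15\REV(M)$. Under the full rank condition the equations $\bar c_i=W_i$ have a solution, so $c_i^\circ$ solves them. Then all values enter $\EF(c^\circ)$ and have zero expected profit, and the revenue is the welfare of the second-price auction.

For the second part, run $\EF(c/2)$ with the fees of $M$ itself. A value that enters $M$ pays an expected fee of at least $\bar c_i/2-\Delta_i$, by Lemma~\ref{lem:half} and \eqref{eq:key}. A value that stays out of $M$ has $\bar c_i\ge U_i\ge0$, so its expected fee in $\EF(c/2)$ is nonnegative. Hence
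\[
\REV(M)=\sum_i\E[e_i(\bar c_i+p_i^*)]\ \le\ 2\,\REV(\EF(c/2))+\sum_i\E[e_i(p_i^*+2\delta_i)],
\]
and the last sum is at most $\LA+2\,\SP\le3\,\LA$.
\end{proof}

\begin{remark}[Bounded fees]
The regression can be restricted to fees in $[-B,B]$ or in $[0,B]$. The same proof then gives the ratio $\frac15$ against all DSIC interim IR mechanisms whose fees obey the same restriction.
\end{remark}

\begin{remark}[Why rigidity disappears]
Fix gross profits $U_i$. By linear programming duality, the largest fee revenue that all values accept equals the minimum of $\E[\lambda(v_i)U_i(v_i)]$ over all $\lambda\ge0$ with $\E[\lambda(v_i)\mid v_{-i}]=1$. The multiplier $\lambda$ can be huge on a rare value, so the revenue can hinge on allocations that almost never occur. The maximum of $\Gamma_i$ is the same minimum, with $W_i$ in place of $U_i$ and with the extra constraint $\lambda\le2$.
\end{remark}

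\section{A Lookahead Theorem for Bayesian Mechanisms}\label{sec:bayes}

In this section we compare with $\OPT_{\rm BIC}$. We then show that lotteries are needed for this benchmark (Section~\ref{sec:lotteries}) and extend the results beyond a single item (Section~\ref{sec:beyond}).

The \emph{Bayesian lookahead auction} is the best BIC interim IR mechanism that sells only to the highest bidder. Denote its revenue by $\BLA$. The restriction makes feasibility automatic, so the auction is found by solving $n$ separate single-bidder linear programs of polynomial size.

\begin{theorem}\label{thm:bayes}
For every distribution, $\displaystyle\BLA\ \ge\ \frac{2}{3(1+\ln3)}\,\OPT_{\rm BIC}\ \ge\ 0.317\cdot\OPT_{\rm BIC}$.
\end{theorem}

\begin{proof}
Let $M=(x,p)$ be BIC and interim IR. For $\alpha\in[\frac13,1]$ we define a mechanism $M_\alpha$. Bidder $i$ chooses a contract $o\in D_i\cup\{\bot\}$ and submits a bid. He pays the fee $\alpha\,p_i(o,v_{-i})$. If he is the highest bidder, then with probability $x_i(o,v_{-i})$ he receives the item and also pays $t_i$. For the empty contract, $x_i(\bot,\cdot)=p_i(\bot,\cdot)=0$. Here $v_{-i}$ denotes the bids of the others, and their choices of contract play no role.

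Under every contract, truthful bidding is dominant. Fix $i$ and $v_i$, and let
\[
G(o)=\E[x_i(o,v_{-i})(v_i-t_i)^+\mid v_i],\qquad P(o)=\E[p_i(o,v_{-i})\mid v_i].
\]
The bidder chooses a contract $o_\alpha$ that attains $V(\alpha)=\max_o\{G(o)-\alpha P(o)\}$. The direct mechanism that makes these choices for the bidders is BIC and interim IR, and it sells only to the highest bidder. Hence $\REV(M_\alpha)\le\BLA$.

Let $U$ be the expected profit of the value $v_i$ in $M$. Since $(v_i-t_i)^+\le v_i$ and $M$ is BIC and interim IR, we have $V(1)\le U$. The contract $o=v_i$ shows that
\[
V(\tfrac13)\ \ge\ U+\tfrac23P(v_i)-\E[x_i(v)\min(v_i,t_i)\mid v_i].
\]
The function $V$ is continuous and piecewise linear, and $V'(\alpha)=-P(o_\alpha)$ at all but finitely many points. Therefore
\[
\int_{1/3}^1P(o_\alpha)\,d\alpha\ =\ V(\tfrac13)-V(1)\ \ge\ \tfrac23P(v_i)-\E[x_i(v)\min(v_i,t_i)\mid v_i].
\]
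In $M_\alpha$ this value pays at least $\alpha P(o_\alpha)$ in expectation. Averaging over $v_i$, summing over $i$, and applying \eqref{eq:sp}, we get
\[
\ln3\cdot\BLA\ \ge\ \int_{1/3}^1\frac{\REV(M_\alpha)}{\alpha}\,d\alpha\ \ge\ \tfrac23\REV(M)-\SP .
\]
The theorem follows because $\SP\le\BLA$.
\end{proof}

The constant cannot exceed $\frac12$, by the usual example for the lookahead auction. Let $v_2=1$, and let $v_1$ be $1/\varepsilon$ with probability $\varepsilon$ and $1+\varepsilon$ otherwise. Selling only to bidder $1$ yields at most $1+\varepsilon$. Offering him the price $1/\varepsilon$, and otherwise selling to bidder $2$, yields $2-\varepsilon$.

\subsection{Lotteries Are Necessary}\label{sec:lotteries}

The next proposition shows that no deterministic auction, and in particular not that of Theorem~\ref{thm:simple}, can approximate the Bayesian benchmark.

\begin{proposition}
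For every integer $m\ge1$ there is a distribution for two bidders on which every deterministic BIC interim IR mechanism has revenue at most $\frac{264}{m}\OPT_{\rm BIC}$.
\end{proposition}

\begin{proof}
We use unnormalized weights in place of probabilities. Let $N=m^3$ and $K=28mN$. Enumerate the grid $\{\frac1m,\frac2m,\dots,1\}^3$ as $\xi_1,\dots,\xi_N$, and define vectors in $[0,1]^4$ by
\[
\beta_k=(\xi_k,\,1),\qquad \phi_k=\bigl(\tfrac12\xi_k,\ 1-\tfrac14\|\xi_k\|^2\bigr).
\]
Then $\beta_k\cdot\phi_{k'}=1+\frac14(\|\xi_k\|^2-\|\xi_k-\xi_{k'}\|^2)$. With $\gamma=1/(4m^2)$, it follows that $\beta_k\cdot\phi_k\ge1$, and that $\beta_k\cdot\phi_k\ge\beta_k\cdot\phi_{k'}+\gamma$ for $k'\ne k$.

Bidder $2$ has four small values $s_1,\dots,s_4$. Bidder $1$ has the large values $w_k=K^k$, for $k\le N$, and four small values $g_1,\dots,g_4$. The profile $(w_k,s_j)$ has weight $\beta_k(j)/w_k$, and the profile $(g_j,s_j)$ has weight $4N+1$. The small values are chosen so small that together they contribute at most $1$ to the welfare. Each large value contributes at most $4$.

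Offer bidder $1$ a choice among $N$ contracts and the empty contract. Contract $k$ gives the item with probability $\phi_k(j)$ on the signal $s_j$, and charges $\gamma w_k$ on the signal $s_4$. The profit of $w_k$ from contract $k'$ is proportional to $w_k\,\beta_k\cdot\phi_{k'}-\gamma w_{k'}$. He therefore chooses some $k'\ge k$ and contributes at least $\gamma$. So $\OPT_{\rm BIC}\ge N\gamma=m/4$.

Now take a deterministic BIC interim IR mechanism with nonnegative revenue. The welfare is at most $4N+1$, so each value $g_j$ has profit at most $1$. Since $g_j$ knows that the signal is $s_j$ and may report $w_k$, we get $p_1(w_k,s_j)\ge-1$. Individual rationality of $w_k$ gives $\sum_j\beta_k(j)p_1(w_k,s_j)\le4w_k$. Hence $p_1(w_k,s_j)\le m(4w_k+3)\le7mw_k$ for all $j$.

Suppose that $w_k$ and $w_{k'}$, with $k'<k$, have the same allocation vector in $\{0,1\}^4$. By BIC, $w_k$ pays no more than he would by reporting $w_{k'}$, so he contributes at most $28mw_{k'}/w_k\le1/N$. At most $16$ large values have no such $k'$, and each of them contributes at most $4$. The revenue is thus at most $1+64+1=66$.
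\end{proof}

\subsection{Beyond a Single Item}\label{sec:beyond}

\paragraph{Matroids.} Suppose that the sets of bidders that can be served together are the independent sets of a loopless matroid. Call a bidder \emph{highest} if he belongs to the greedy basis $B$. Let $t_i$ be the largest $\theta$ for which $\{j\ne i:v_j\ge\theta\}$ spans $i$, or $0$ if there is none. Let $\SP=\E[\sum_{i\in B}t_i]$ be the VCG revenue. Then the highest bidders form a feasible set, and $i$ is highest if $v_i>t_i$ and is not highest if $v_i<t_i$. Besides these facts, the proofs of the ratios in Theorems~\ref{thm:simple} and~\ref{thm:bayes} use only \eqref{eq:sp}. The ratios therefore carry over once we verify this inequality, which is standard (cf.\ \cite{CFK14}).

Fix $v$ and $\theta>0$, and let $Z=\{i:\min(v_i,t_i)\ge\theta\}$. This is the set of elements that are not coloops in the restriction of the matroid to $\{j:v_j\ge\theta\}$. The greedy basis contains a basis of this restriction, so $B\cap Z$ is a basis of $Z$. Thus $|I\cap Z|\le|B\cap Z|$ for every independent set $I$. Integrating over $\theta$ gives $\sum_{i\in I}\min(v_i,t_i)\le\sum_{i\in B}t_i$, as required.

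\paragraph{Additive bidders.} Suppose that there are several items, that the bidders are additive, and that all values are arbitrarily correlated. Let $t_{ij}$ be the highest value for item $j$ among the bidders other than $i$. In $M_\alpha$, if $i$ is the highest bidder for item $j$, give it to him with probability $x_{ij}(o,v_{-i})$ at the price $t_{ij}$. Then $G(o)=\sum_j\E[x_{ij}(o,v_{-i})(v_{ij}-t_{ij})^+\mid v_i]$, and \eqref{eq:sp} holds item by item. The proof of Theorem~\ref{thm:bayes} is otherwise unchanged. Hence selling each item only to its highest bidder extracts at least $0.317$ of the optimal Bayesian revenue.

\section{The Price of Mandatory Participation}\label{sec:hard}

In this section all mechanisms are DSIC and interim IR.

\begin{theorem}\label{thm:hard}
For every $n\ge2$ and every $\varepsilon>0$:
\begin{enumerate}
\item A deterministic mechanism with revenue at least $\frac1{n+2}\OPT_{\rm DSIC}$ can be computed in polynomial time.
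\item It is NP-hard to approximate $\OPT_{\rm det}$ within a ratio of $\frac{1+\varepsilon}{n}$.
\item There is a distribution with $\OPT_{\rm det}\le\frac{1+\varepsilon}{n}\OPT_{\rm DSIC}$.
\item There is a distribution on which every mechanism that sells only to the highest bidder, even a randomized one, has revenue at most $\varepsilon\cdot\OPT_{\rm det}$.
\end{enumerate}
\end{theorem}

The last three statements come from a single construction. We describe it in Section~\ref{sec:construction}, and derive the theorem from two bounds on its revenue in Section~\ref{sec:analysis}.

\subsection{Part 1: the Construction}\label{sec:construction}

Let $H$ be a hypergraph with at least one edge, in which every edge has at least two vertices. Let $K\ge3$ and $L\ge1$ be integers, and let $\eta>0$ be small. Every two bidders will compete over the vertices of a private copy of $H$. A bidder yields significant fees only if he wins a vertex of every edge against every opponent. We repeat this in $L$ rounds, so that the fees dominate the price payments.

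A \emph{contest} is a triple $\kappa=(\ell,\{i,j\},b)$, where $\ell\in[L]$ is a round, $i\ne j$ are bidders, and $b$ is a vertex. A \emph{prize} is a pair $(\ell,i)$. Assign distinct powers $K,K^2,K^3,\dots$ to all contests and prizes, and denote them $z_\kappa$ and $z_{\ell,i}$.

\paragraph{Scenarios.} The distribution is a mixture of product distributions, called \emph{scenarios}. A scenario $\sigma$ has a weight $\pi_\sigma$, an \emph{owner}, a \emph{partner}, and a \emph{base value} for each bidder. Bidders other than the owner and the partner have base value $0$. There is one scenario $R(\ell,i)$ for each prize. For each contest $\kappa$ and each of its two bidders $i$, with $j$ denoting the other bidder, there are scenarios $A(\kappa,i)$ and $B(\kappa,i)$.
\begin{center}
\begin{tabular}{l|l|l|l}
scenario & owner: base value & partner: base value & weight\\\hline
$R(\ell,i)$ & $i$: $z_{\ell,i}$ & any fixed bidder other than $i$: $0$ & $1/z_{\ell,i}$\\
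$A(\kappa,i)$ & $i$: $\eta$ & $j$: $0$ & $1$\\
$B(\kappa,i)$ & $i$: $\eta$ & $j$: $z_\kappa$ & $1/z_\kappa$
\end{tabular}
\end{center}

\paragraph{Probes.} A \emph{probe} is a rare value of one bidder that occurs only in specified scenarios. Its role is to add a participation constraint. The values marked ``tiny'' are distinct numbers in $(0,\eta)$. There is a clause probe for every round $\ell$, all bidders $i\ne j$, and every edge $Q$ of $H$.
\begin{center}
\begin{tabular}{l|l|l|l}
probe & bidder & value & scenarios\\\hline
tag of $\sigma$ & partner of $\sigma$ & tiny & $\sigma$\\
guard $(\kappa,i)$ & $i$ & $z_\kappa-1$ & $B(\kappa,i)$\\
link $(\kappa,i)$ & $i$ & tiny & $A(\kappa,i)$ and $B(\kappa,i)$\\
clause $(\ell,i,j,Q)$ & $i$ & tiny & $R(\ell,i)$ and $A((\ell,\{i,j\},b),i)$ for all $b\in Q$
\end{tabular}
\end{center}

\paragraph{The distribution.} Let $w_i^\sigma(g)$ equal $1$ if $g$ is the base value of $i$ in $\sigma$, equal $\eta$ if $g$ is a probe of $i$ that occurs in $\sigma$, and equal $0$ otherwise. The weight of a profile $v$ is
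\[
f(v)=\sum_\sigma\pi_\sigma\prod_i w_i^\sigma(v_i).
\]
The distribution is proportional to $f$, and we measure all revenues with respect to $f$. Only two bidders vary within a scenario, so the support has size polynomial in $n$, $L$ and the size of $H$.

We write $O(\eta)$ for a quantity bounded by $\eta$ times a fixed polynomial in the number of scenarios, the number of probes, and the largest value. For example, the profiles that contain a probe have total weight $O(\eta)$. We choose $\eta$ so that the $O(\eta)$ terms in each proof below add up to at most $1$. Polynomially many bits suffice for this.

\paragraph{The participation constraints.} For a mechanism with fees $c_i$ and gross profits $u_i$, define
\[
C_i^\sigma=\pi_\sigma\sum_{v_{-i}}\Bigl(\prod_{j\ne i}w_j^\sigma(v_j)\Bigr)c_i(v_{-i}),\qquad
U_i^\sigma(g)=\pi_\sigma\sum_{v_{-i}}\Bigl(\prod_{j\ne i}w_j^\sigma(v_j)\Bigr)u_i(g,v_{-i}).
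\]
Let $S_i(g)$ be the set of scenarios in which bidder $i$ can have the value $g$. No probe equals a base value, so $w_i^\sigma(g)$ is the same for all $\sigma\in S_i(g)$. The total fee paid by $g$ is therefore $\sum_{\sigma\in S_i(g)}C_i^\sigma$ if $g$ is a base value, and $\eta$ times this sum if $g$ is a probe. In both cases, interim IR for $g$ is equivalent to
\begin{equation}\label{eq:ir}
\sum_{\sigma\in S_i(g)}C_i^\sigma\ \le\ \sum_{\sigma\in S_i(g)}U_i^\sigma(g).
\end{equation}
The \emph{base signal} of $i$ in $\sigma$ is the profile $s_i^\sigma$ of the base values of the other bidders. Since $0\le u_i(g,\cdot)\le g$,
\begin{equation}\label{eq:base}
\pi_\sigma\,u_i(g,s_i^\sigma)\ \le\ U_i^\sigma(g)\ \le\ \pi_\sigma\,u_i(g,s_i^\sigma)+O(\eta).
\end{equation}

\subsection{Part 2: Analysis of the Revenue}\label{sec:analysis}

Given a mechanism and a contest $\kappa$ between $i$ and $j$, let $\chi(\kappa,i)$ be the probability that $i$ receives the item when $v_i=z_\kappa-1$, $v_j=z_\kappa$, and all other values are $0$.

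\begin{proposition}\label{prop:upper}
The revenue of every DSIC interim IR mechanism is at most
\[
2n^2+1+\sum_{\ell\in[L]}\sum_{i\in[n]}\min\Bigl\{1,\ \min_{j\ne i,\ Q}\ \sum_{b\in Q}\chi\bigl((\ell,\{i,j\},b),i\bigr)\Bigr\},
\]
where $Q$ ranges over the edges of $H$.
\end{proposition}

\begin{proposition}\label{prop:lower}
Suppose that numbers $\rho(\kappa,i)\ge0$ satisfy $\rho(\kappa,i)+\rho(\kappa,j)=1$ for every contest $\kappa$ between $i$ and $j$, and $\sum_{b\in Q}\rho((\ell,\{i,j\},b),i)\ge1$ for all $\ell$, all $i\ne j$ and all edges $Q$. Then some DSIC interim IR mechanism has revenue at least $nL(1-\frac2K)-1$. If all the numbers are $0$ or $1$, the mechanism is deterministic.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
For the first statement, let $\Phi_i$ be the maximum of $\E[c_i]$ subject to $\bar c_i(v_i)\le v_i$ for all $v_i$. This is a linear program. Always giving the item to $i$ and charging him the optimal $c_i(v_{-i})$ is a deterministic DSIC interim IR mechanism with revenue $\Phi_i$. The fees of any DSIC interim IR mechanism are feasible for these programs, because $u_i\le v_i$. Its price payments total at most $\LA+\SP\le2\,\LA$, by Lemma~\ref{lem:account}. Hence $\OPT_{\rm DSIC}\le2\,\LA+\sum_i\Phi_i$, and the best of these $n+1$ mechanisms has the required revenue.

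For the other statements, choose $K$ and $L$ so large that
\[
\frac{L+2n^2+1}{nL(1-\frac2K)-1}<\frac{1+\varepsilon}{n}\qquad\text{and}\qquad\frac{2n^2+1}{nL(1-\frac2K)-1}<\varepsilon .
\]
Suppose that $H$ is $2$-colorable, that is, its vertices can be colored with two colors so that no edge is monochromatic. For $i<j$, let $\rho$ give the vertices of one color to $i$ and those of the other color to $j$. By Proposition~\ref{prop:lower}, $\OPT_{\rm det}\ge nL(1-\frac2K)-1$.

Suppose that $H$ is not $2$-colorable, and consider a deterministic mechanism. If $\chi(\kappa,i)=1$, then by monotonicity $i$ wins at the profile where $v_i=v_j=z_\kappa$ and all other values are $0$. Hence $\chi(\kappa,i)$ and $\chi(\kappa,j)$ are not both $1$. Fix a round $\ell$ and a pair $\{i,j\}$, and color each vertex $b$ by the value of $\chi((\ell,\{i,j\},b),i)$. Some edge is monochromatic, and on this edge $\chi$ vanishes for one of the two bidders. So in each round at most one bidder has a nonzero term in Proposition~\ref{prop:upper}, and $\OPT_{\rm det}\le L+2n^2+1$. Deciding $2$-colorability of hypergraphs is NP-complete \cite{Lov73}, which proves the second statement.

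For the third statement, let $H$ be a triangle. It is not $2$-colorable, but $\rho\equiv\frac12$ satisfies the conditions of Proposition~\ref{prop:lower}.

For the fourth statement, let $H$ be a single edge, which is $2$-colorable. A mechanism that sells only to the highest bidder has $\chi\equiv0$, so its revenue is at most $2n^2+1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:upper}}

Write the mechanism in standard form. We bound the price payments and the fees separately.

\paragraph{Price payments.} The profiles that contain a probe contribute $O(\eta)$, and so do the values that are at most $\eta$. It remains to consider profiles of base values in which bidder $i$ has a value $z$ that is a power of $K$. His signal is then either all zeros, or all zeros except for one $\eta$. There are $n$ such signals. Given one of them, the possible values $z$ are distinct powers of $K$, and each has weight $1/z$. By Lemma~\ref{lem:standard}, the price payments on this signal are at most
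\[
\sum_d q_d\,\tau_d\sum_{z\ge d}\frac1z\ \le\ \frac{K}{K-1}\sum_d q_d\ \le\ 2 .
\]
Thus all price payments total at most $2n^2+O(\eta)$.

\paragraph{Fees.} Fix a bidder $i$. By \eqref{eq:ir}, his probes pay at most $O(\eta)$ in total, and his value $0$ pays at most $0$. His value $z_\kappa$ occurs in a single scenario, in which he is the partner. The tag of that scenario is tiny and occurs nowhere else, so \eqref{eq:ir} for the tag shows that $z_\kappa$ pays at most $O(\eta)$.

The remaining values of $i$ are $\eta$ and the values $z_{\ell,i}$. They are his base values in the scenarios that he owns. Together they pay $\sum_\ell T_\ell$, where
\[
T_\ell=C_i^{R(\ell,i)}+\sum_\kappa\Bigl(C_i^{A(\kappa,i)}+C_i^{B(\kappa,i)}\Bigr)
\]
and $\kappa$ ranges over the contests of round $\ell$ that involve $i$. Apply \eqref{eq:ir} and \eqref{eq:base} to the value $z_{\ell,i}$, to a link, to a guard, and to a clause probe, respectively:
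\begin{align}
C_i^{R(\ell,i)}&\le1+O(\eta),\label{eq:prize}\\
C_i^{A(\kappa,i)}+C_i^{B(\kappa,i)}&\le O(\eta),\label{eq:link}\\
C_i^{B(\kappa,i)}&\le\chi(\kappa,i)+O(\eta),\label{eq:guard}\\
C_i^{R(\ell,i)}+\sum_{b\in Q}C_i^{A((\ell,\{i,j\},b),i)}&\le O(\eta).\label{eq:clause}
\end{align}
In \eqref{eq:guard} we used that the gross profit of the guard on the base signal is at most $z_\kappa\chi(\kappa,i)$, and that the scenario has weight $1/z_\kappa$.

Adding \eqref{eq:prize} to all the inequalities \eqref{eq:link} of round $\ell$ gives $T_\ell\le1+O(\eta)$. Now fix $j$ and $Q$. Add \eqref{eq:clause}, the inequalities \eqref{eq:guard} for the contests $(\ell,\{i,j\},b)$ with $b\in Q$, and the inequalities \eqref{eq:link} for the other contests of $i$ in this round. Every term of $T_\ell$ appears exactly once on the left, so
\[
T_\ell\ \le\ \sum_{b\in Q}\chi\bigl((\ell,\{i,j\},b),i\bigr)+O(\eta).
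\]
Summing over the rounds and the bidders proves the proposition. \qed

\subsection{Proof of Proposition~\ref{prop:lower}}

\paragraph{The allocation.} A bid in $(K^{r-1},K^r]$, for $r\ge1$, has \emph{level} $r$. Bids of at most $1$ never win. Among the other bids, one of the highest level wins, and ties are broken by a priority order attached to that level. If $K^r=z_\kappa$ for a contest $\kappa$ between $i$ and $j$, the order starts with $i,j$ with probability $\rho(\kappa,i)$, and with $j,i$ otherwise. All remaining ties are broken by index. For each choice of the orders the allocation is feasible and monotone. The winner pays the infimum of his winning bids, so the auction is DSIC. Let $u_i\ge0$ denote the expected profit in this auction, before fees.

Put $\gamma=1-\frac2K$. On his base signal, the value $z_{\ell,i}$ wins and pays $1$. On his base signal, the guard $(\kappa,i)$ has the same level as the partner, so with probability $\rho(\kappa,i)$ he wins and pays $z_\kappa/K$. By \eqref{eq:base},
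\begin{equation}\label{eq:profits}
U_i^{R(\ell,i)}(z_{\ell,i})\ge\gamma,\qquad U_i^{B(\kappa,i)}(z_\kappa-1)\ge\gamma\,\rho(\kappa,i).
\end{equation}

\paragraph{The fees.} We choose the fees so that
\[
C_i^{R(\ell,i)}=\gamma,\qquad C_i^{B(\kappa,i)}=\gamma\,\rho(\kappa,i),\qquad C_i^{A(\kappa,i)}=-\gamma\,\rho(\kappa,i),
\]
and $C_i^\sigma=0$ whenever $i$ does not own $\sigma$. For each $\sigma$ owned by $i$, charge $i$ the amount $C_i^\sigma/(\eta\pi_\sigma)$ on the signal in which the partner of $\sigma$ bids the tag of $\sigma$ and all the others bid $0$. Charge no fee on any other signal. The tag of $\sigma$ occurs only in $\sigma$, so these fees produce the required numbers. They do not depend on the bid of $i$, so the mechanism remains DSIC.

We now verify \eqref{eq:ir}. Its left side is $0$ for the values $0$, $\eta$ and $z_\kappa$, for the tags, and for the links. For the values $z_{\ell,i}$ and for the guards, \eqref{eq:ir} follows from \eqref{eq:profits}. For a clause probe the left side is
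\[
\gamma\Bigl(1-\sum_{b\in Q}\rho\bigl((\ell,\{i,j\},b),i\bigr)\Bigr)\le0 .
\]
So the mechanism is interim IR. The base values of each bidder pay $L\gamma$ in fees. The fees of the probes are $O(\eta)$ in absolute value, and the price payments are nonnegative. The revenue is therefore at least $nL\gamma-1$. \qed

\end{document}
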